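\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\OO{{\mathcal O}}
\def\Q{{\mathcal Q}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Gauss maps and generic vanishing]{Gauss maps and generic vanishing: \\ Chern numbers of subvarieties of abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in positive characteristic the cotangent bundle of a smooth subvariety of an abelian variety is, numerically, an arbitrary globally generated bundle. In any abelian variety of dimension greater than $2n$, the rescaled Chern numbers of smooth $n$-dimensional subvarieties approximate those of any globally generated bundle on any $n$-dimensional variety. This determines all linear inequalities satisfied by the Chern numbers and degrees of such subvarieties. In particular Green-Lazarsfeld's inequality $\chi(\omega_X)\ge 0$ fails for them in every dimension $n\ge 4$, while it holds when the dimension or the codimension is at most $3$.
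\end{abstract}

\maketitle
\setlength{\parskip}{.08in}

\section{Introduction}

Unless otherwise stated, the ground field $k$ is algebraically closed of characteristic $p>0$, and a \emph{variety} is an integral projective $k$-scheme. The paper has two parts:

\noindent (1) a construction of smooth subvarieties, inside any smooth variety of large enough dimension, whose cotangent bundle is numerically as close as one wishes to a prescribed globally generated bundle (Theorem \ref{main});

\noindent (2) as an application, the complete list of the linear inequalities among the Chern numbers and the degrees of the smooth subvarieties of an abelian variety (Corollary \ref{cone}). They are those of Fulton and Lazarsfeld \cite{fl}, and no others. This tells exactly which linear numerical consequences of generic vanishing remain true in characteristic $p$ (Theorems \ref{signs} and \ref{range}).

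To put (2) in context, recall that the Generic Vanishing Theorem of Green and Lazarsfeld \cite{gl} is known to fail in characteristic $p$ for varieties which are generically finite over an abelian variety, by the examples of Hacon and Kov\'acs \cite{hk} and of Filipazzi \cite{fi}. A substitute, involving the action of Frobenius, was developed by Hacon and Patakfalvi \cite{hp}. Two things could still be hoped for. The first is that the theorem holds for \emph{subvarieties} of abelian varieties. This is asserted by Pareschi \cite[Theorem 1.5]{pa}, with an argument based on gaussian maps. The second is that its numerical consequences survive. In this direction Baudin \cite{ba} proved that $\chi(\omega_X)\ge 0$ for weakly ordinary smooth varieties of maximal Albanese dimension, and asked whether negative values occur in general. Our results show that even the numerical consequences fail, for smooth subvarieties, in every abelian variety of dimension at least $9$. In particular Theorem 1.5 and Corollary 1.6 of \cite{pa} cannot hold as stated (see Remark \ref{gap}).

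Here are the precise statements.

\subsection{Motivation: the Euler characteristic of fourfolds}\label{motivation} The mechanism is already visible in the first case where a sign goes wrong. Let $X$ be a smooth fourfold and let $c_i=c_i(\Omega^1_X)$. By Riemann-Roch
\[720\,\chi(\omega_X)=-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4 .\]
If $X$ lies in an abelian variety then $\Omega^1_X$ is globally generated. This alone does not make the right hand side non-negative: evaluated on the bundle $\OO(1)\oplus\OO^{\oplus 3}$ on $\PP^4$, it equals $-1$. Over the complex numbers generic vanishing prevents $\Omega^1_X$ from resembling such a bundle. In characteristic $p$ nothing does.

\begin{theorem}\label{intro} Every abelian variety of dimension at least $9$ contains a smooth fourfold $X$ with $\chi(\omega_X)<0$.
\end{theorem}

\subsection{}\label{discussion} The idea is as follows. We would like $X$ to imitate a given variety $Z$, with a given globally generated bundle $E$ in the role of the cotangent bundle. Write $E$ as a quotient of a trivial bundle, with kernel $Q^\vee$. Then $Q$ should play the role of the normal bundle. Now $Q$ \emph{is} a normal bundle, namely that of the zero section in the projective completion $Y$ of its own total space. The trouble is that the tangent bundle of $Y$ is far from trivial.

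The zero section is cut out by a section of a globally generated bundle $G$ on $Y$. We replace $G$ by a high Frobenius pullback. The Chern classes grow, while $Y$ stays the same, so that in the limit the tangent bundle of $Y$ becomes negligible. A twist by a fixed very ample line bundle is negligible as well, and it is enough to make the general zero locus smooth. Finally, a finite cover of fixed degree moves this zero locus into the abelian variety.

Several ingredients have a history. The use of Frobenius to produce surfaces with unbounded $c_1^2/c_2$ goes back to Szpiro \cite{sz} (see Urz\'ua \cite{ur} for density results). Frobenius twists of tautological bundles underlie the counterexamples to Kodaira vanishing of Lauritzen and Rao \cite{lr}, and Totaro \cite{to} detected related counterexamples by means of Euler characteristics. The final covering is a variant of that of Bloch and Gieseker \cite{bg}.

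\subsection{Chern numbers and Gauss maps}\label{statement} Fix $n\ge 1$. Let $R_n$ be the space of real polynomials in $c_1,\dots,c_n,h$ which are homogeneous of weight $n$, where $c_i$ has weight $i$ and $h$ has weight $1$. An $n$-dimensional variety $Z$, with a vector bundle $E$ and a $\QQ$-Cartier divisor $D$, defines the linear form
\[\nu(Z,E,D)\in R_n^\vee,\qquad P\mapsto \int_Z P\bigl(c_1(E),\dots,c_n(E),D\bigr).\]
In intersection numbers we do not distinguish line bundles from divisors, and we often omit pullbacks.

\begin{theorem}\label{main} Let $W$ be a smooth variety of dimension $g\ge 2n$ and let $L$ be an ample line bundle on $W$. Let $Z$ be an $n$-dimensional variety, $E$ a globally generated vector bundle on $Z$, and $D$ a nef $\QQ$-Cartier divisor on $Z$. Then there exist smooth $n$-dimensional varieties $X_i$, unramified morphisms $X_i\to W$, positive integers $t_i$ and positive real numbers $\mu_i$ such that
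\[\lim_{i\to\infty}\ \mu_i\,\nu(X_i,\Omega^1_{X_i},t_iL)=\nu(Z,E,D).\]
If $g>2n$, the morphisms $X_i\to W$ can be taken to be closed embeddings.
\end{theorem}

When $W$ is an abelian variety $A$ this is optimal, because the triples $(X_i,\Omega^1_{X_i},t_iL)$ are themselves of the form $(Z,E,D)$. Thus a homogeneous polynomial inequality $\Phi(\nu)\ge 0$, linear or not, holds for all smooth $n$-dimensional subvarieties of $A$ if and only if it holds for all such triples.

For a smooth $n$-dimensional subvariety $X\subset A$ we have the \emph{Gauss map} $\gamma_X:X\to \mathbb G$, where $\mathbb G$ is the Grassmannian of rank $n$ quotients of $H^0(A,\Omega^1_A)$. It pulls the universal quotient bundle back to $\Omega^1_X$. For a partition $\lambda$ let
\[s_\lambda=\det(c_{\lambda_i-i+j})\]
be the Schur polynomial (with $c_0=1$, and $c_i=0$ for $i<0$). The products $s_\lambda h^{n-|\lambda|}$, with $0\le|\lambda|\le n$, form a basis of $R_n$.

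\begin{corollary}\label{cone} Let $A$ be an abelian variety of dimension greater than $2n$.

\noindent (a) The numerical class of any $n$-dimensional subvariety of $\mathbb G$ is a limit of positive multiples of classes $(\gamma_X)_*[X]$, with $X\subset A$ a smooth $n$-dimensional subvariety.\footnote{Irreducibility imposes non-linear conditions on the class of a subvariety of a Grassmannian; see Coskun and Ross \cite{cr} for the complex case. The point is that, in the limit, being a Gauss image imposes no further condition.}

\noindent (b) Let $P=\sum b_\lambda s_\lambda h^{n-|\lambda|}\in R_n$. The inequality
\[\int_XP\bigl(c_1(\Omega^1_X),\dots,c_n(\Omega^1_X),L\bigr)\ge 0\]
holds for all smooth $n$-dimensional subvarieties $X\subset A$ and all ample line bundles $L$ on $A$ if and only if $b_\lambda\ge 0$ for all $\lambda$.
\end{corollary}

\subsection{What remains of generic vanishing}\label{gv} Let $X$ be a smooth $n$-dimensional subvariety of $A$. Let $\Q$ be the restriction to $X\times\widehat A$ of a Poincar\'e line bundle, and let $\pi$ be the projection onto $\widehat A$. Generic vanishing, in the form proved by Hacon \cite{ha} in characteristic zero, reads
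\begin{equation}\label{vanishing} R^i\pi_*\Q=0\quad\hbox{for}\quad i<n .
\end{equation}
Together with its Nakano-type version (\cite{gl}, \cite{ps}), it gives, over the complex numbers,
\begin{equation}\label{numerical}
\chi(\omega_X)\ge 0\qquad\hbox{and, more generally,}\qquad(-1)^{n-j}\chi(\Omega^j_X)\ge 0 .
\end{equation}
From dimension four on, each of these inequalities fails in characteristic $p$.

\begin{theorem}\label{signs} Let $n\ge 4$, let $A$ be an abelian variety of dimension greater than $2n$, and let $L$ be an ample line bundle on $A$. There are smooth $n$-dimensional subvarieties $X$ and $X'$ of $A$ such that

\noindent (a) $\chi(\Omega^j_X)$ and $\chi(\Omega^j_{X'})$ are non-zero and of opposite sign, for every $j=0,\dots,n$;

\noindent (b) $\chi(\omega_X)<0$ and $\chi(\omega_X\otimes L)<0$.

\noindent In particular, for $X$ some sheaf $R^i\pi_*\Q$ with $i<n$ has positive rank, and Kodaira vanishing fails for $L_{|X}$.
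\end{theorem}

This contains Theorem \ref{intro}. It also shows that the conjecture of Arapura, Maxim and Wang \cite{amw}, predicting (\ref{numerical}) for complex projective manifolds with nef cotangent bundle, has no analogue in characteristic $p$. On the positive side, we have the following exact range.

\begin{theorem}\label{range} For positive integers $n$ and $c$ the following are equivalent:

\noindent (a) $\chi(\omega_X\otimes a^*L)\ge 0$ for every unramified morphism $a:X\to A$ from a smooth variety of dimension $n$ to an abelian variety of dimension $n+c$, and every nef line bundle $L$ on $A$;

\noindent (b) $n\le 3$ or $c\le 3$.

\noindent If $n\ge 4$ and $c\ge 5$ then (a) fails already for closed embeddings.
\end{theorem}

Another complex result relying on generic vanishing is the Severi inequality $K_X^n\ge 2\,n!\,\chi(\omega_X)$, proved by Pardini \cite{pr} for surfaces and by Barja \cite{bj} and Zhang \cite{zh} in general. For surfaces it holds in all characteristics, by Yuan and Zhang \cite{yz}. For smooth subvarieties in characteristic $p$ the right constant turns out to be exponential, rather than factorial.

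\begin{corollary}\label{severi} Every smooth $n$-dimensional subvariety $X$ of an abelian variety satisfies
\[|\chi(\omega_X)|\le 24\,(2\pi)^{-n}K_X^n .\]
If $n$ is even, every abelian variety of dimension greater than $2n$ contains a smooth $n$-dimensional subvariety $X$ such that
\[(-1)^{\frac n2+1}\chi(\omega_X)>2\,(2\pi)^{-n}K_X^n>0 .\]
\end{corollary}

Some limits of these results should be pointed out. Theorem \ref{main} describes the closure of a set of rays; it does not say which Chern numbers are attained exactly. In Theorem \ref{range} we do not know whether the counterexamples with $c=4$ can be taken to be embeddings. Finally, we do not determine the analogue of Corollary \ref{cone} in characteristic zero.

Section \ref{section2} is devoted to Theorem \ref{main}, and Corollary \ref{cone} is deduced in Section \ref{section3}. In Section \ref{section4} we expand the Riemann-Roch formula in Schur polynomials. The remaining statements are proved in Section \ref{section5}.

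\section{Proof of Theorem \ref{main}}\label{section2}

\subsection{Preliminaries} We will repeatedly use the following fact, valid in any characteristic (\cite[Example 12.1.7]{fu}). If $B$ is a globally generated bundle on a variety $Y$, then $s_\lambda(B)\cap[Y]$ is represented by a non-negative cycle. Therefore
\begin{equation}\label{positivity}
\int_Y s_\lambda(B)\,H^{\dim Y-|\lambda|}\ge 0\qquad\hbox{for every nef divisor $H$.}
\end{equation}
This applies in particular to the Chern classes $c_i=s_{(i)}$.

We also need two statements of Bertini type. Since generic smoothness is not available, we prove them by counting conditions on first order jets.

\begin{lemma}\label{zeros} Let $Y$ be a smooth variety of dimension $n+r$, with $n,r\ge 1$. Let $B$ be a globally generated bundle of rank $r$ and $H$ a very ample line bundle on $Y$. Then the zero scheme of a general section of $B\otimes H$ is a smooth $n$-dimensional variety.
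\end{lemma}

\begin{proof} Let $V=H^0(Y,B\otimes H)$. The bundle $B\otimes H$ is a quotient of a direct sum of copies of $H$. Hence $V$ surjects onto the $1$-jets of $B\otimes H$ at any point, and onto the sum of its fibres at any two distinct points.

Given $y\in Y$, consider the sections $s$ such that $s(y)=0$ and the differential $ds_y:T_yY\to (B\otimes H)(y)$ is not surjective. They form a subset of $V$ of codimension $r+(n+1)>\dim Y$. So the open set $U\subset V$ of sections transversal to the zero section is non-empty. Their zero schemes are smooth of pure dimension $n$. They are non-empty because, by (\ref{positivity}),
\[\int_Yc_r(B\otimes H)H^n=\sum_{i=0}^r\int_Yc_i(B)H^{n+r-i}>0 .\]

It remains to prove connectedness. Let $\mathcal Z\to U$ be the universal zero scheme, which is smooth and projective over $U$. The complement of the diagonal in $\mathcal Z\times_U\mathcal Z$ is dense, since $n\ge 1$. It is also an open subset of a vector bundle over the complement of the diagonal in $Y\times Y$. Therefore $\mathcal Z\times_U\mathcal Z$ is irreducible. Let $\mathcal Z\to U'\to U$ be the Stein factorization, so that $U'\to U$ is finite \'etale. Then $U'\times_UU'$ is irreducible, being the image of $\mathcal Z\times_U\mathcal Z$. Its diagonal is open and closed, hence $U'=U$.
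\end{proof}

\begin{lemma}\label{transfer} Let $S$ and $W$ be smooth varieties of dimensions $n\ge 1$ and $g\ge 2n$, with very ample line bundles $H$ and $L$ respectively. There is a smooth $n$-dimensional subvariety $X\subset W\times S$ such that:

\noindent (a) the projection $X\to W$ is unramified, and it is a closed embedding if $g>2n$;

\noindent (b) $L_{|X}\cong H_{|X}$, and $[X]=\sum_{i=0}^gL^iH^{g-i}$ in the Chow ring of $W\times S$;

\noindent (c) in the Grothendieck group of $X$ we have $[\Omega^1_X]=[\Omega^1_S]_{|X}+\xi_{|X}$, where
\[\xi=[\Omega^1_W]-(g+1)[L^{-1}]+[\OO_W].\]
\end{lemma}

\begin{proof} Embed $S$ by $H$. The union of its embedded tangent spaces has dimension at most $2n$, and its secant variety has dimension at most $2n+1$. So a general linear projection (or a linear inclusion) gives an unramified morphism $j:S\to\PP^g$ with $j^*\OO(1)=H$, which is a closed embedding if $g>2n$.

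Next, take $g+1$ general sections of $L$. They have no common zero, so they define a finite morphism $f:W\to\PP^g$. At a point $w\in W$ their $1$-jets form a square matrix of size $g+1$, whose corank is that of $df_w$. Since $L$ is very ample, the linear map sending the sections to this matrix is surjective. Matrices of corank $i$ have codimension $i^2$. Hence the locus $\Sigma_i\subset W$ where $df$ has corank $i$ satisfies
\begin{equation}\label{corank}\dim\Sigma_i\le g-i^2\le g-i .\end{equation}

We claim that, for general $\sigma\in \mathrm{PGL}_{g+1}$, the morphism
\[f\times\sigma j:W\times S\to\PP^g\times\PP^g\]
is transversal to the diagonal. Transversality fails at $(w,x)$ exactly when $\sigma j(x)=f(w)$ and the induced map $T_xS\to\mathrm{coker}(df_w)$ is not surjective. In that case $w\in\Sigma_i$ for some $i\ge 1$. Fix $w\in\Sigma_i$ and $x\in S$. The elements $\sigma$ such that $\sigma j(x)=f(w)$ form a coset of the stabilizer of $f(w)$, of codimension $g$. This stabilizer acts transitively on the injective linear maps $T_xS\to T_{f(w)}\PP^g$. Among these maps, those which do not surject onto the $i$-dimensional space $\mathrm{coker}(df_w)$ have codimension at least $n-i+1$. By (\ref{corank}) the bad triples $(w,x,\sigma)$ with $w\in\Sigma_i$ have dimension at most
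\[(g-i)+n+\dim \mathrm{PGL}_{g+1}-g-(n-i+1)=\dim \mathrm{PGL}_{g+1}-1 .\]
This proves the claim.

For such a $\sigma$ let $X$ be the preimage of the diagonal. It is smooth of pure dimension $n$. The image of the irreducible variety $W\times S$ has dimension $g+n>g$, so $X$ is non-empty and connected by the Fulton-Hansen theorem \cite{fh}, which holds in any characteristic. The projection $X\to W$ is a base change of $\sigma j$, whence (a). Part (b) follows from the equality $f=\sigma j$ on $X$ and from the formula for the class of the diagonal of $\PP^g\times\PP^g$. The conormal bundle of $X$ in $W\times S$ is the restriction of $f^*\Omega^1_{\PP^g}$, so (c) follows from the Euler sequence.
\end{proof}

\subsection{First step: the ambient variety} We take up the notation of Theorem \ref{main}. Let $\mathcal C\subset R_n^\vee$ be the closure of the set of all forms $\mu\,\nu(X,\Omega^1_X,tL)$. Here $\mu>0$, $t$ is a positive integer, and $X$ is a smooth $n$-dimensional variety with an unramified morphism to $W$ (a closed embedding, if $g>2n$). We must prove that $\nu(Z,E,D)\in\mathcal C$.

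We make three reductions. Replacing $L$ by a multiple can only shrink $\mathcal C$, so we assume that $L$ is very ample. By de Jong's theorem \cite{dj} there is a generically finite surjective morphism from a smooth variety onto $Z$. Pulling back $E$ and $D$ multiplies $\nu(Z,E,D)$ by the degree, so we assume that $Z$ is smooth. Finally $\nu(Z,E,D)$ depends continuously on $D$ and $\mathcal C$ is closed, so we assume that $D$ is an ample $\QQ$-divisor.

Choose an exact sequence of vector bundles on $Z$
\[0\to Q^\vee\to\OO_Z^{\oplus N}\to E\to 0\]
with $r=\mathrm{rk}\,Q\ge 1$. Then $Q$ is globally generated and $c(E)=c(Q^\vee)^{-1}$. Let $\rho:Y\to Z$ be the projective bundle of lines in $Q\oplus\OO_Z$, and let $G$ be the tautological quotient:
\[0\to\OO_Y(-1)\to\rho^*Q\oplus\OO_Y\to G\to 0 .\]
Thus $Y$ is smooth of dimension $n+r$, and $G$ is globally generated of rank $r$.

We identify $Z$ with the section of $\rho$ given by the line $0\oplus\OO_Z$. The image of $(0,1)$ is a section of $G$ which vanishes exactly along $Z$. The lines spanned by vectors $(v,1)$ form a neighborhood of $Z$, isomorphic to the total space of $Q$. On it $G\cong\rho^*Q$, and the section is $v\mapsto -v$. Therefore
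\begin{equation}\label{section}
c_r(G)=[Z]\qquad\hbox{and}\qquad c(G^\vee)^{-1}{}_{|Z}=c(E).
\end{equation}
The line bundle $\OO_Y(1)$ is $\rho$-ample and trivial on $Z$. Twisting it by a large multiple of $\rho^*D$ and passing to a power, we find a very ample line bundle $H$ on $Y$ and a positive integer $m$ such that
\begin{equation}\label{H} H_{|Z}=mD .\end{equation}
The data $Y$, $G$, $H$ and $m$ are fixed from now on.

\subsection{Conclusion of the proof of Theorem \ref{main}} Let $F:Y\to Y$ be the absolute Frobenius. For $q=p^e$ we set
\[G_q=(F^e)^*G\otimes H .\]
The bundle $(F^e)^*G$ is a quotient of a trivial bundle. By Lemma \ref{zeros} a general section of $G_q$ vanishes along a smooth $n$-dimensional variety $S_q\subset Y$, with normal bundle ${G_q}_{|S_q}$. Applying Lemma \ref{transfer} to $(S_q,H_{|S_q})$ and $(W,L)$ we get a smooth $n$-dimensional variety
\[X_q\subset W\times S_q\subset W\times Y ,\]
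which is unramified over $W$, and embedded in $W$ if $g>2n$. Let
\[\Gamma=\sum_{i=0}^gL^iH^{g-i}\qquad\hbox{and}\qquad\eta=\xi+[\Omega^1_Y] ,\]
respectively in the Chow ring and in the Grothendieck group of $W\times Y$. These classes do not depend on $q$, and
\begin{equation}\label{classes}
[X_q]=\Gamma\cdot c_r(G_q),\qquad[\Omega^1_{X_q}]=(\eta-[G_q^\vee])_{|X_q},\qquad L_{|X_q}\cong H_{|X_q}.
\end{equation}

Pulling back by $F^e$ raises line bundles to the $q$-th power. By the splitting principle $c_j((F^e)^*G)=q^jc_j(G)$, so that
\[c_i(G_q)=\sum_{j=0}^i\binom{r-j}{i-j}\,q^j\,c_j(G)\,H^{i-j}\qquad (0\le i\le r).\]
This is a polynomial in $q$ of degree at most $i$, and the coefficient of $q^i$ is $c_i(G)$. Let $\beta_i$ be the part of degree $i$ of $c(G^\vee)^{-1}$. Since $c(\eta-[G_q^\vee])=c(\eta)\,c(G_q^\vee)^{-1}$, the class $c_i(\eta-[G_q^\vee])$ is also a polynomial in $q$ of degree at most $i$, and the coefficient of $q^i$ is $\beta_i$.

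Now let $c_{i_1}\cdots c_{i_l}h^b$ be a monomial of weight $n$. By (\ref{classes}) the number
\[\int_{X_q}c_{i_1}(\Omega^1_{X_q})\cdots c_{i_l}(\Omega^1_{X_q})\,L^b\]
is a polynomial in $q$ of degree at most $r+n-b$. The coefficient of $q^{r+n-b}$ is
\begin{align*}
\int_{W\times Y}\Gamma\,c_r(G)\,\beta_{i_1}\cdots\beta_{i_l}H^b
&=(L^g)\int_Yc_r(G)\,\beta_{i_1}\cdots\beta_{i_l}H^b\\
&=(L^g)\,m^b\int_Zc_{i_1}(E)\cdots c_{i_l}(E)\,D^b .
\end{align*}
In the first equality only the term $L^g$ of $\Gamma$ contributes, for dimension reasons. The second one follows from (\ref{section}) and (\ref{H}). Therefore, letting $t_q=\lceil q/m\rceil$,
\[\lim_{q\to\infty}\ \frac{1}{(L^g)\,q^{n+r}}\ \nu(X_q,\Omega^1_{X_q},t_qL)=\nu(Z,E,D).\]
This proves Theorem \ref{main}.\qed

\section{Proof of Corollary \ref{cone}}\label{section3}

For (a), let $Z\subset\mathbb G$ be an $n$-dimensional subvariety and let $U$ be the universal quotient bundle. We apply Theorem \ref{main} with $W=A$, $E=U_{|Z}$ and $D=0$. Since $\gamma_{X_i}^*U=\Omega^1_{X_i}$, the degree of any polynomial of weight $n$ in the Chern classes of $U$ on $\mu_i(\gamma_{X_i})_*[X_i]$ converges to its degree on $[Z]$. These Chern classes generate the Chow ring of $\mathbb G$, and (a) follows.

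In (b), the condition $b_\lambda\ge 0$ is sufficient by (\ref{positivity}), as $\Omega^1_X$ is globally generated. Its necessity follows at once from the next Proposition. As in \cite{fl}, the test objects are Schubert varieties.

\begin{proposition}\label{extremal} Let $A$ be an abelian variety of dimension $g\ge 2n$, let $L$ be an ample line bundle on $A$, and let $\lambda$ be a partition with $|\lambda|\le n$. There are $X_i\to A$, $t_i$ and $\mu_i$ as in Theorem \ref{main} such that
\[\lim_{i\to\infty}\mu_i\int_{X_i}s_\kappa(\Omega^1_{X_i})\,(t_iL)^{n-|\kappa|}=\begin{cases}1&\hbox{if $\kappa=\lambda$}\\ 0&\hbox{otherwise}\end{cases}\]
for all partitions $\kappa$ with $|\kappa|\le n$. If $|\lambda|=n$ one can take $t_i=1$.
\end{proposition}

\begin{proof} Let $U$ be the universal bundle on the Grassmannian of rank $n$ quotients of $k^{2n}$. By Giambelli's formula and the duality theorem (\cite[\S 14.7]{fu}) there is a Schubert variety $T$ of dimension $|\lambda|$ on which, for $|\kappa|=|\lambda|$, the class $s_\kappa(U)$ has degree $1$ if $\kappa=\lambda$ and degree $0$ otherwise. Let $Z=T\times\PP^{n-|\lambda|}$. Let $E$ be the pullback of $U$, and let $D$ be the pullback of the hyperplane class.

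If $|\kappa|>|\lambda|$ then $s_\kappa(E)$ vanishes on $Z$, and if $|\kappa|<|\lambda|$ then $D^{n-|\kappa|}=0$. Hence $\nu(Z,E,D)$ takes the value $1$ on $s_\lambda h^{n-|\lambda|}$ and vanishes on the other elements of the basis. Now we apply Theorem \ref{main}. If $|\lambda|=n$, the integer $t_i\ge 1$ occurs only in terms tending to zero, and these still tend to zero when it is replaced by $1$.
\end{proof}

\section{Riemann-Roch and Schur polynomials}\label{section4}

By Corollary \ref{cone}, the sign of an Euler characteristic is governed by the expansion of the Riemann-Roch formula in Schur polynomials. In this section we compute the coefficients we need. Our reference for symmetric functions is \cite[Chapter I]{ma}.

\subsection{Preliminaries} Let $\varphi(x)=\sum u_ix^i$ be a power series over a $\QQ$-algebra, with $u_0=1$, and write $1/\varphi(-x)=\sum v_ix^i$, with $v_i=0$ for $i<0$. There is a unique homomorphism from the ring of symmetric functions which sends the elementary functions to the $u_i$. It sends the complete functions to the $v_i$, and the Schur function of $\lambda$ to
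\begin{equation}\label{JT} d_\lambda(\varphi)=\det(v_{\lambda_i-i+j}).\end{equation}
If $y_1,\dots,y_n$ are the Chern roots of a bundle $E$, the dual Cauchy identity gives
\begin{equation}\label{cauchy}\prod_i\varphi(y_i)=\sum_\lambda d_\lambda(\varphi)\,s_\lambda(E).\end{equation}
Pieri's rule gives $v_au_b=d_{(a,1^b)}(\varphi)+d_{(a+1,1^{b-1})}(\varphi)$ for $a,b\ge 1$. Since $v_1=u_1$, for $n\ge 3$ we get
\begin{equation}\label{hooks}
\begin{gathered}
d_{(1^n)}(\varphi)=u_n,\qquad d_{(2,1^{n-2})}(\varphi)=u_1u_{n-1}-u_n,\\
d_{(3,1^{n-3})}(\varphi)=v_2u_{n-2}-u_1u_{n-1}+u_n .
\end{gathered}
\end{equation}

\begin{notation} We denote by $B_i$ the Bernoulli numbers, and we set
\begin{gather*}
\tau(x)=\frac{x}{1-e^{-x}}=1+\frac x2+\sum_{i\ge 2}\frac{B_i}{i!}x^i,\\
\tau_z(x)=\tau((1-z)x)+zx=1+\frac{1+z}{2}\,x+\sum_{i\ge 2}\frac{B_i}{i!}(1-z)^ix^i .
\end{gather*}
We abbreviate $d_\lambda=d_\lambda(\tau)$. This is the value of $d_\lambda(\tau_z)\in\QQ[z]$ at $z=0$. Recall that $B_i=0$ for odd $i\ge 3$, while
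\begin{equation}\label{euler}\frac{B_i}{i!}=(-1)^{\frac i2+1}\,\frac{2\zeta(i)}{(2\pi)^i}\qquad\hbox{for even $i\ge 2$.}\end{equation}
\end{notation}

\begin{lemma}\label{RR} For a smooth $n$-dimensional variety $X$ and a line bundle $L$ on $X$,
\begin{align}
\label{RR1}\chi(\omega_X\otimes L)&=\sum_{|\lambda|\le n}\frac{d_\lambda}{(n-|\lambda|)!}\int_Xs_\lambda(\Omega^1_X)\,L^{n-|\lambda|},\\
\label{RR2}\sum_{j=0}^n(-1)^{n-j}\chi(\Omega^j_X)\,z^j&=\sum_{|\lambda|=n}d_\lambda(\tau_z)\int_Xs_\lambda(\Omega^1_X).
\end{align}
\end{lemma}

\begin{proof} Let $y_1,\dots,y_n$ be the Chern roots of $\Omega^1_X$. The Todd class of $X$ is $\prod\tau(-y_i)$, and $e^x\tau(-x)=\tau(x)$. So (\ref{RR1}) follows from Hirzebruch-Riemann-Roch and (\ref{cauchy}).

Likewise, the left hand side of (\ref{RR2}) equals
\[(-1)^n\int_X\prod_i(1-ze^{y_i})\,\tau(-y_i)=\int_X\prod_i\psi(y_i),\]
where $\psi(x)=(1-ze^{-x})\tau(x)=(1-z)\tau(x)+zx$. Note that $\psi((1-z)x)=(1-z)\tau_z(x)$. Since there are $n$ factors, the products $\prod\psi(y_i)$ and $\prod\tau_z(y_i)$ have the same part of degree $n$. We conclude again by (\ref{cauchy}).
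\end{proof}

\subsection{Signs and size of the coefficients}

\begin{lemma}\label{three} If $\lambda$ has at most three parts then $d_\lambda\ge 0$.
\end{lemma}

\begin{proof} We have $1/\tau(-x)=(e^x-1)/x$, so $v_i=1/(i+1)!$ for $i\ge 0$. Let $l$ be the number of parts of $\lambda$ and let $m_i=\lambda_i-i+l+1$, a strictly decreasing sequence. Multiplying the $i$-th row by $m_i!$ reduces the following determinant to Vandermonde's:
\begin{equation}\label{vandermonde}
\det\Bigl(\frac1{(\lambda_i-i+j+1)!}\Bigr)_{1\le i,j\le l}=\frac{\prod_{i<j}(m_i-m_j)}{\prod_im_i!}>0 .
\end{equation}
If $l\le 2$, or if $l=3$ and $\lambda_3\ge 2$, all the indices in (\ref{JT}) are non-negative, so $d_\lambda$ is the determinant (\ref{vandermonde}).

It remains to consider $\lambda=(a,b,1)$. Here the two matrices differ only in the entry $(3,1)$, which is $0$ in (\ref{JT}) and $1$ in (\ref{vandermonde}). Its cofactor is
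\[\frac1{(a+2)!\,(b+2)!}-\frac1{(a+3)!\,(b+1)!}=\frac{a-b+1}{(a+3)!\,(b+2)!} .\]
Since $(m_1,m_2,m_3)=(a+3,b+2,2)$ and $a\ge b\ge 1$, we obtain
\[d_{(a,b,1)}=\frac{a-b+1}{(a+3)!\,(b+2)!}\Bigl(\frac{(a+1)b}2-1\Bigr)\ge 0 .\qedhere\]
\end{proof}

\begin{lemma}\label{opposite} For each $n\ge 4$ there are partitions $\lambda$ and $\lambda'$ of $n$ such that $d_{\lambda'}(\tau_z)=-d_\lambda(\tau_z)$, and the coefficients of $1,z,\dots,z^n$ in this polynomial are all non-zero.
\end{lemma}

\begin{proof} We apply (\ref{hooks}) to $\varphi=\tau_z$. If $n$ is even then $u_{n-1}=0$, hence
\[d_{(1^n)}(\tau_z)=-d_{(2,1^{n-2})}(\tau_z)=\frac{B_n}{n!}(1-z)^n .\]
If $n$ is odd then $u_n=u_{n-2}=0$, hence
\[d_{(2,1^{n-2})}(\tau_z)=-d_{(3,1^{n-3})}(\tau_z)=\frac{B_{n-1}}{2\,(n-1)!}(1+z)(1-z)^{n-1} .\]
The coefficient of $z^j$ in $(1+z)(1-z)^{n-1}$ is $(-1)^j\binom nj\frac{n-2j}n$, which is non-zero because $n$ is odd.
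\end{proof}

For instance, the formula of Subsection \ref{motivation} becomes
\[720\,\chi(\omega_X)=6s_{(4)}+9s_{(3,1)}+5s_{(2,2)}+s_{(2,1,1)}-s_{(1,1,1,1)} .\]

Let $f^\lambda$ be the dimension of the irreducible complex representation of the symmetric group associated to $\lambda$. By Pieri's rule
\begin{equation}\label{volume}c_1^n=\sum_{|\lambda|=n}f^\lambda s_\lambda .\end{equation}

\begin{lemma}\label{size} If $|\lambda|=n$ then $|d_\lambda|\le 24\,(2\pi)^{-n}f^\lambda$.
\end{lemma}

\begin{proof} Let $w_i$ be the image of the $i$-th power sum under the homomorphism attached to $\tau$. Then
\[\sum_{i\ge 1}\frac{w_i}ix^i=\log\frac{e^x-1}x=\frac x2+\sum_{j\ge 1}(-1)^{j-1}\frac{\zeta(2j)}j\Bigl(\frac x{2\pi}\Bigr)^{2j}.\]
By the Frobenius formula $d_\lambda=\sum_{|\kappa|=n}\chi^\lambda(\kappa)\,w_{\kappa_1}w_{\kappa_2}\cdots/z_\kappa$. Here $\chi^\lambda$ is the character associated to $\lambda$, and $z_\kappa$ is the order of the centralizer of a permutation of cycle type $\kappa$. Since $|\chi^\lambda(\kappa)|\le f^\lambda$, the ratio $|d_\lambda|/f^\lambda$ is at most the coefficient of $x^n$ in
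\begin{align*}
\exp\Bigl(\sum_{i\ge 1}\frac{|w_i|}ix^i\Bigr)&=e^{x/2}\,\frac{x/2}{\sin(x/2)}\\
&=e^{x/2}\Bigl(1+2\sum_{j\ge 1}(1-2^{1-2j})\,\zeta(2j)\Bigl(\frac x{2\pi}\Bigr)^{2j}\Bigr).
\end{align*}
Now $(1-2^{1-2j})\zeta(2j)=\sum_{l\ge 1}(-1)^{l-1}l^{-2j}$ lies between $0$ and $1$. Therefore that coefficient is at most
\[2\,(2\pi)^{-n}\sum_{i\equiv n\ (\mathrm{mod}\ 2)}\frac{\pi^i}{i!}\ \le\ 2\cosh(\pi)\,(2\pi)^{-n}<24\,(2\pi)^{-n}.\qedhere\]
\end{proof}

\section{Proof of Theorems \ref{signs} and \ref{range} and of Corollary \ref{severi}}\label{section5}

\subsection{Proof of Theorem \ref{signs}} Let $\lambda$ and $\lambda'$ be as in Lemma \ref{opposite}. Exchanging them if necessary, we assume that $d_\lambda<0$. Let $X_i$ and $X_i'$ be the subvarieties of $A$ provided by Proposition \ref{extremal} for $\lambda$ and $\lambda'$, with $t_i=1$. By Lemma \ref{RR},
\[\mu_i\sum_j(-1)^{n-j}\chi(\Omega^j_{X_i})\,z^j\ \longrightarrow\ d_\lambda(\tau_z)\]
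coefficient by coefficient, while the corresponding limit for $X'_i$ is $-d_\lambda(\tau_z)$. Moreover both $\mu_i\chi(\omega_{X_i})$ and $\mu_i\chi(\omega_{X_i}\otimes L)$ tend to $d_\lambda$. So (a) and (b) hold for $X=X_i$ and $X'=X'_i$ with $i$ large.

By base change, the rank of $R^i\pi_*\Q$ is $h^i(X,\alpha_{|X})$ for general $\alpha\in\widehat A$. If these ranks were zero for all $i<n$, we would have
\[\chi(\omega_X)=(-1)^n\chi(X,\alpha_{|X})=h^n(X,\alpha_{|X})\ge 0,\]
contradicting (b). Finally, $\chi(\omega_X\otimes L)<0$ forces $H^i(X,\omega_X\otimes L)\ne 0$ for some odd $i$.\qed

\subsection{Proof of Theorem \ref{range}} Assume (b), and let $a:X\to A$ be unramified. Its normal bundle $N$ has rank $c$ and sits in the exact sequence
\[0\to N^\vee\to\OO_X^{\oplus n+c}\to\Omega^1_X\to 0 .\]
Hence $c_i(\Omega^1_X)$ is the $i$-th complete symmetric function of the Chern roots of $N$, and $s_\lambda(\Omega^1_X)$ is the Schur function of $\lambda$ in these $c$ variables. It vanishes if $\lambda$ has more than $c$ parts. So only partitions with at most $\min(n,c)\le 3$ parts contribute to (\ref{RR1}). By Lemma \ref{three} and (\ref{positivity}) all their contributions are non-negative. This proves (a).

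Conversely, let $n\ge 4$ and $c\ge 4$. Let $A_0$ be an abelian variety of dimension $4+c\ge 8$, with an ample line bundle $L_0$. Since $d_{(1,1,1,1)}=-1/720$, Proposition \ref{extremal} and (\ref{RR1}) provide a smooth fourfold $X_0$, unramified over $A_0$, such that $\chi(\omega_{X_0}\otimes L_0)<0$. It is embedded if $c\ge 5$. Let $A_1$ be an abelian variety of dimension $n-4$, with an ample line bundle $L_1$. Then $X=X_0\times A_1\to A_0\times A_1$ has the required dimensions, and
\[\chi\bigl(\omega_X\otimes(L_0\boxtimes L_1)\bigr)=\chi(\omega_{X_0}\otimes L_0)\,\chi(L_1)<0 .\]
So (a) fails.\qed

\subsection{Proof of Corollary \ref{severi}} All the numbers $\int_Xs_\lambda(\Omega^1_X)$ are non-negative by (\ref{positivity}). Therefore the first inequality follows from (\ref{RR1}) with $L=\OO_X$, from (\ref{volume}) and from Lemma \ref{size}.

For the second one we apply Proposition \ref{extremal} to $\lambda=(1^n)$. Here $f^\lambda=1$ and $d_\lambda=B_n/n!$. Hence $K_{X_i}^n>0$ for large $i$, and
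\[\lim_{i\to\infty}\frac{\chi(\omega_{X_i})}{K_{X_i}^n}=\frac{B_n}{n!} .\]
Since $\zeta(n)>1$, the assertion follows from (\ref{euler}).\qed

\begin{remark}\label{gap} Theorem \ref{signs} contradicts the assertion that (\ref{vanishing}) holds for all normal Cohen-Macaulay subvarieties of abelian varieties in any characteristic (\cite[Theorem 1.5]{pa}), as well as the Kodaira-type vanishing deduced from it (\cite[Corollary 1.6]{pa}). We point out one step of that argument which is not justified, keeping the notation of \cite[\S 6.2]{pa}. There the non-vanishing of $a_n$ is inferred from an element of $E_n$ whose image under $\phi_{E_n}$ is non-zero and is killed by $\tilde b_{d-1}$. To conclude that the element itself is killed by $b_n$ one needs an additional property, such as the injectivity of $\phi_{B_n}$ on the image of $b_n$, and this is not established. Our examples do not contradict the vanishing criterion in terms of gaussian maps (\cite[Theorem 1.2]{pa}), and no result of that paper is used here.
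\end{remark}

\end{document}
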